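# Hereditary 2-colorability implies polychromatic colorability

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a hereditary family of hypergraphs, let $m_k$ be the least $m$ such that every member has a $k$-coloring in which each edge of size at least $m$ receives all $k$ colors. A central conjecture in the theory of cover-decomposition states that $m_2<\infty$ implies $m_k<\infty$ for all $k$. It was known only for $m_2=2$. We prove it with a bound polynomial in $k$: if $m_2\le h$, then $m_k\le h^{O(h)}k^{9+2\log_2h}$. We also show that, for each fixed $\varepsilon>0$, an edge size linear in $k$ suffices to guarantee all but $\varepsilon k$ of the colors.

## 1. Introduction

All hypergraphs are finite, logarithms are in base 2, and colorings need not use all available colors. The *trace* of $H=(V,E)$ on $X\subseteq V$ has vertex set $X$ and edges $e\cap X$, $e\in E$. A family $\mathcal F$ of hypergraphs is *hereditary* if it is closed under taking traces and deleting edges. Let $m_k(\mathcal F)$ be the least $m$ such that every member of $\mathcal F$ has a $k$-coloring in which every edge of size at least $m$ receives all $k$ colors. If there is no such $m$, put $m_k(\mathcal F)=\infty$.

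Hypergraphs defined by points and geometric ranges form hereditary families, and so do their duals. In the dual case, $m_k$ is the covering multiplicity needed to split a covering into $k$ coverings. The following conjecture goes back to the survey of Pach, Pálvölgyi and Tóth [12], and is Conjecture 2.1 in the recent survey [3].

**Conjecture.** *If $\mathcal F$ is hereditary and $m_2(\mathcal F)<\infty$, then $m_k(\mathcal F)<\infty$ for all $k$.*

Keszegh and Pálvölgyi [8] suggest that even $m_k=O(k\,m_2)$ might always hold.

### Previous results

Berge [1] proved that $m_2=2$ implies $m_k=k$. This was the only value of $m_2$ for which the conjecture was known [3]. In particular, it was open whether $m_2=3$ implies $m_3<\infty$.

Other positive results use the structure of particular families:

- For halfplanes [15], and more generally for pseudohalfplanes and ABA-free hypergraphs [8], shallow hitting sets give $m_k=2k-1$.
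- For translates of a convex polygon, $m_k=O(k)$ [6]. For octants, $m_k$ is polynomially bounded [2].
- For points and homothets of a convex polygon, self-coverability shows that $m_2<\infty$ implies a polynomial bound on $m_k$ [9].

For general hereditary families, the third of Pálvölgyi's notes [13] gives examples with $m_3\ge(8/3-o(1))m_2$. It also bounds the integrality gap of the weighted transversal problem by $5000\,m_2$. This provides one cheap transversal, but not several disjoint ones.

Heredity cannot be dropped. For example, shift-chains of uniformity at least 4 are 2-colorable [14], but no uniformity guarantees a polychromatic 3-coloring [16].

### New results

Let $h\ge2$ be an integer. Call $H=(V,E)$ **$h$-splittable** if for every $X\subseteq V$ there is a map $\sigma_X:X\to\{-1,1\}$ that is non-constant on $e\cap X$ whenever $e\in E$ and $|e\cap X|\ge h$. This property passes to traces. A hereditary family has $m_2\le h$ exactly when all its members are $h$-splittable.

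**Theorem 1.** *There is an absolute constant $C$ with the following property. Let $H$ be $h$-splittable and put $b=8+2\log h$. For every integer $k\ge1$ and every $0<\varepsilon\le1$, there is a $k$-coloring of $H$ in which every edge of size at least*
$$h^{Ch}\,k\,\varepsilon^{-b}$$
*misses fewer than $\varepsilon k$ colors.*

For fixed $h$ and $\varepsilon$, the threshold is linear in $k$. Taking $\varepsilon=1/k$ proves the conjecture.

**Corollary 2.** *If $\mathcal F$ is hereditary and $m_2(\mathcal F)\le h$, then for all $k$,*
$$m_k(\mathcal F)\le h^{Ch}\,k^{9+2\log h}.$$

The stronger possible bounds $m_k=O(k\,m_2)$ and $m_k\le\mathrm{poly}(k,m_2)$ are not proved here.

### Outline

Section 2 shows that, with only $O(\log M)$ colors, we can ensure that no color dominates any large edge of size at most $M$.

To handle still larger edges, we use the least constant $A$ for which a bound of the form $Ak^{b+1}$ holds in all traces of the given hypergraph. At first, $A$ may depend on the number of vertices.

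Section 3 combines these two ingredients. It gives $m$-colorings in which every edge of size at least $m$ receives $m/R$ colors, where $R$ is only polylogarithmic in $A$. Section 4 raises this fraction to nearly 1, by splitting color classes in two and merging the halves along an expander.

Together these steps give $A\le h^{O(h)}(\log A)^{O(1)}$, which bounds $A$ in terms of $h$ alone.

Throughout, $H=(V,E)$ is $h$-splittable, the maps $\sigma_X$ are fixed, and
$$s=4h,\qquad b=8+2\log h.$$
In the proofs, all implied constants are absolute.

## 2. Edges of bounded size

The goal of this section is the following statement.

**Proposition 3.** *Let $M\ge2$ and $0<\eta\le1$, and let $q\ge(8s/\eta)^s\log M$ be an integer. Every $X\subseteq V$ has a $q$-coloring such that, for every edge $e$ with $|e\cap X|\le M$, each color appears at most $\eta|e\cap X|+s$ times on $e\cap X$.*

By passing to a trace, we may assume that $X=V$. We may also assume $|V|\ge2$.

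The first lemma uses all the maps $\sigma_X$ at once. Its proof is in the spirit of the linear algebra proofs of the Sauer–Shelah lemma.

**Lemma 4.** *For every $Y\subseteq V$ there is a bijection $f\mapsto X_f$ from $\{-1,1\}^Y$ to the subsets of $Y$ with the following property: if $e\in E$ and $f$ is constant on $e\cap Y$, then $|e\cap X_f|<h$.*

*Proof.* For $X\subseteq Y$, define a function on $\{-1,1\}^Y$ by
$$P_X(f)=\prod_{v\in X}\bigl(1+\sigma_X(v)f(v)\bigr).$$
It equals $\pm\prod_{v\in X}f(v)$ plus a combination of monomials indexed by proper subsets of $X$. The multilinear monomials form a basis of the real functions on the cube, so the $P_X$ do too.

The square matrix $(P_X(f))_{X,f}$ is therefore nonsingular. A nonzero term of its determinant gives a bijection $f\mapsto X_f$ with $P_{X_f}(f)\ne0$. This means that $f$ agrees with $\sigma_{X_f}$ on $X_f$. If $f$ is constant on $e\cap Y$, then $\sigma_{X_f}$ is constant on $e\cap X_f$, so $|e\cap X_f|<h$. ∎

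For a nonnegative weighting $\mu$ of subsets of $V$, let $|\mu|$ be the total weight, and put
$$\Delta_\mu(u)=\max_{v\in V\setminus\{u\}}\ \sum_{S\ni u,v}\mu(S).$$

**Lemma 5.** *Let $Y\subseteq V$, and let $\mu$ be supported on $s$-element sets of the form $e\cap Y$ with $e\in E$. Then*
$$\sum_{u\in Y}\Delta_\mu(u)\ge2^{-s-1}|\mu|.$$

*Proof.* Assume $|\mu|>0$ and choose $f\in\{-1,1\}^Y$ uniformly at random. For $S$ in the support of $\mu$, let $I_S$ be the indicator that $f$ is constant on $S$. Its mean is $\rho=2^{1-s}$. For $u\in Y$ put
$$D(u)=\sum_{S\ni u}\mu(S),\qquad Z_u=\sum_{S\ni u}\mu(S)I_S.$$
Then $\mathbb EZ_u=\rho D(u)$ and $\sum_uD(u)=s|\mu|$.

If $S\cap S'=\{u\}$, then $I_S$ and $I_{S'}$ are independent. In every case their covariance is at most $\rho$. For fixed $S\ni u$, the sets $S'$ containing $u$ and another vertex of $S$ have total weight at most $s\Delta_\mu(u)$. Hence
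$$\operatorname{Var}Z_u\le\rho s\,D(u)\Delta_\mu(u).$$

By Lemma 4, $X_f$ is a uniformly random subset of $Y$. The indicator of $u\in X_f$ thus has mean $1/2$ and variance $1/4$. By Cauchy–Schwarz,
$$\mathbb E\bigl[Z_u\mathbf 1_{u\in X_f}\bigr]\ge\tfrac12\rho D(u)-\tfrac12\sqrt{\rho s\,D(u)\Delta_\mu(u)}.$$
On the other hand, Lemma 4 gives
$$\sum_{u\in Y}\mathbb E\bigl[Z_u\mathbf 1_{u\in X_f}\bigr]=\sum_S\mu(S)\,\mathbb E\bigl[I_S\,|S\cap X_f|\bigr]\le h\rho|\mu|=\tfrac14s\rho|\mu|.$$
Combining these and applying Cauchy–Schwarz again,
$$\tfrac12s\rho|\mu|\le\sum_{u\in Y}\sqrt{\rho s\,D(u)\Delta_\mu(u)}\le s\sqrt{\rho|\mu|\sum_{u\in Y}\Delta_\mu(u)}.$$
Thus $\sum_{u\in Y}\Delta_\mu(u)\ge\rho|\mu|/4$. ∎

A *kernel* is a nonnegative $V\times V$ matrix $w$ with zero diagonal and all row sums equal to 1. Write $w(S)=\sum_{u,v\in S}w(u,v)$.

**Lemma 6.** *Let $N\ge2$ be an integer and $0<\eta\le1$. Let $\mathcal S$ be the family of sets of size at least $\max(s,\eta N)$ that are contained in an edge of size at most $N$. There is a kernel $w$ such that*
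$$w(S)\ge\frac N8\left(\frac{\eta}{2s}\right)^s\qquad\text{for all }S\in\mathcal S.$$

*Proof.* Assume $\mathcal S\neq\emptyset$. For a probability distribution $\nu$ on $\mathcal S$, the maximum of $\sum_S\nu(S)w(S)$ over all kernels is $\sum_{u\in V}\Delta_\nu(u)$. By the minimax theorem, it suffices to prove the claimed lower bound for this last sum, for every $\nu$.

For each $S\in\mathcal S$ fix an edge $e_S\supseteq S$ of size at most $N$. Form $Y$ by taking each vertex independently with probability $1/N$. Say that $S$ *survives* if $e_S\cap Y$ is an $s$-element subset of $S$. This has probability at least
$$\binom{|S|}{s}N^{-s}(1-1/N)^N\ge\tfrac14(\eta/s)^s.$$

Define $\mu_Y$ by letting every surviving $S$ contribute weight $\nu(S)$ to $e_S\cap Y$. As $e_S\cap Y\subseteq S$, we have $\Delta_{\mu_Y}(u)\le\Delta_\nu(u)$ for all $u$. Lemma 5 now gives
$$\frac1N\sum_{u\in V}\Delta_\nu(u)=\mathbb E\sum_{u\in Y}\Delta_\nu(u)\ge2^{-s-1}\,\mathbb E|\mu_Y|\ge\frac18\left(\frac\eta{2s}\right)^s.\qquad∎$$

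The next lemma is the weighted form of the majority coloring theorem of Girão, Kittipassorn and Popielarz [7] and of Knox and Šámal [10]. We include their short argument.

**Lemma 7.** *For every kernel $w$ and integer $q\ge1$, there is a $q$-coloring of $V$ such that every monochromatic set $S$ satisfies $w(S)\le2|S|/q$.*

*Proof.* There are finitely many colorings, so by taking limits we may assume that all off-diagonal entries of $w$ are positive. Then $w$ has a positive stationary distribution $\pi$. Give the arc $(u,v)$ weight $\pi(u)w(u,v)$. The arcs entering or leaving $u$ have total weight $2\pi(u)$.

Choose a coloring $c$ minimizing the total weight of monochromatic arcs. The monochromatic arcs at $u$ have weight at most $2\pi(u)/q$, since otherwise recoloring $u$ would decrease the total. Hence $\sum_{v:\,c(v)=c(u)}w(u,v)\le2/q$. Sum this over $u\in S$. ∎

*Proof of Proposition 3.* Put $L=\lceil\log M\rceil\le2\log M$. For $j=1,\dots,L$, apply Lemma 6 with $N=2^j$ and with $\eta/2$ in place of $\eta$. Let $w$ be the average of the resulting $L$ kernels, and color $V$ by Lemma 7.

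Suppose that an edge $e$ with $|e|\le M$ contains a monochromatic set $S$ with $|S|>\eta|e|+s$. Choose $N=2^j$ with $N/2<|e|\le N$. Then
$$\frac N{8L}\left(\frac\eta{4s}\right)^s\le w(S)\le\frac{2N}q.$$
So $q\le32(4s/\eta)^s\log M$. Since $s\ge8$, this contradicts the assumption on $q$. ∎

## 3. Spreading every large edge over many colors

Call an integer $A\ge2$ **admissible** for $H$ if the following holds for every $X\subseteq V$ and every integer $k\ge1$: there is a $k$-coloring of $X$ in which every set $e\cap X$ of size at least $Ak^{b+1}$ receives all $k$ colors.

The integer $|V|+2$ is vacuously admissible. An integer admissible for $H$ is also admissible for every trace of $H$.

**Proposition 8.** *There is an absolute constant $C_1$ such that the following holds. If $A$ is admissible, there is an integer $R$, depending only on $h$ and $A$, with*
$$2^h\le R\le h^{C_1h}(\log A)^4$$
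*and with this property:*

> $(*)$ *For every integer $m\ge1$, there is an $m$-coloring of $V$ in which every edge of size at least $m$ receives at least $m/R$ colors.*

We will repeatedly split the color classes and merge the pieces along a random expander. This resembles the use of expander walks to condense weak random sources by Doron, Moshkovitz, Oh and Zuckerman [5].

**Parameters.** For $i\ge5$ put
$$T_i=2^i,\qquad M_i=A(24T_i)^{b+1},\qquad Q_i=12\left\lceil(96si^2)^s\log M_i\right\rceil.$$
Since $\log M_i\le3(b+1)\,i\log A$, we have
$$\log Q_i\le\log\log A+O\bigl(h\log(hi)\bigr).$$
Choose a sufficiently large absolute constant $C_0\ge5$ and put
$$i_0=\lceil C_0h\log h+4\log\log A\rceil,\qquad R=2^{i_0+1}.$$
For $i\ge i_0$, each of the two terms in the bound on $\log Q_i$ is at most $i/4$. Therefore
$$11si^2\le Q_i\le\sqrt{T_i}\qquad(i\ge i_0).\tag{1}$$
Also $i_0\ge10$, and $R$ satisfies the stated bounds with $C_1=C_0+1$.

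**Lemma 9.** *Let $i\ge i_0$. Every $X\subseteq V$ has a $Q_i$-coloring such that, for every edge $e$, deleting any 11 or fewer color classes leaves at least*
$$(1-i^{-2})\min(|e\cap X|,\,2T_i)-11s$$
*vertices of $e\cap X$.*

*Proof.* We take the product of two colorings.

For the first, use admissibility with $k=24T_i$, and merge the colors into 12 groups of $2T_i$. If $|e\cap X|>M_i$, each of the 12 groups contains at least $2T_i$ vertices of $e\cap X$. Deleting 11 classes of the product coloring leaves some group untouched.

For the second, use Proposition 3 with $M=M_i$, $\eta=1/(12i^2)$ and $q=Q_i/12$. If $x=|e\cap X|\le M_i$, deleting 11 classes of the product removes at most $11(\eta x+s)\le x/i^2+11s$ vertices of $e\cap X$. ∎

**Lemma 10.** *Let $m,Q,T$ be positive integers with $T\ge32$ and $Q\le\sqrt T$. There are permutations $\phi_1,\dots,\phi_Q$ of $[m]$ with the following property. For every $J\subseteq[m]$ with $|J|\le m/T$, at most $|J|/2$ elements $a\in[m]$ satisfy $\phi_c(a)\in J$ for 12 or more values of $c$.*

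*Proof.* Choose the permutations independently and uniformly. Fix $1\le j\le m/T$, and put $x=j/m$ and $r=\lceil j/2\rceil$. Then $Qx\le\sqrt x$.

For a fixed $j$-element set $J$ and $12r$ distinct pairs $(a,c)$, the probability that $\phi_c(a)\in J$ for all these pairs is at most $x^{12r}$. So the probability that some $j$-element set violates the conclusion is at most
$$\binom mj\binom mr(Qx)^{12r}\le(3/x)^{2j}x^{3j}=(9x)^j\le3^{-j}.$$
The sum over $j\ge1$ is less than 1. ∎

*Proof of Proposition 8.* Fix $m$. For an $m$-coloring $\chi$ and an edge $e$, define
$$W_T(\chi,e)=\sum_{a\in[m]}\min\bigl(|e\cap\chi^{-1}(a)|,\,T\bigr).$$
We show that the cap $T$ can be halved at little cost.

**Claim.** *Let $i\ge i_0$ and $T=T_i$. For every $m$-coloring $\chi$ there is an $m$-coloring $\chi'$ such that every edge $e$ satisfies*
$$\min\bigl(W_T(\chi',e),m\bigr)\ge\min\bigl(W_{2T}(\chi,e),m\bigr)-2m/i^2.\tag{2}$$

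Put $Q=Q_i$ and take the permutations from Lemma 10. Color each class $V_a=\chi^{-1}(a)$ by Lemma 9. If $v\in V_a$ receives color $c$, set $\chi'(v)=\phi_c(a)$.

Fix an edge $e$. We may assume $W_T(\chi',e)<m$. Let $J$ be the set of colors that appear at least $T$ times on $e$ under $\chi'$. Then $|J|\le m/T$. Put $x_a=|e\cap V_a|$, and let $y_a$ be the number of vertices of $e\cap V_a$ whose new color lies outside $J$. By definition,
$$W_T(\chi',e)=T|J|+\sum_a y_a.$$

Let $n_a$ be the number of $c\in[Q]$ with $\phi_c(a)\in J$. There are three kinds of old classes.

- Those with $n_a\ge12$. There are at most $|J|/2$ of them, so together they contribute at most $T|J|$ to $W_{2T}(\chi,e)$.
- Those with $1\le n_a\le11$. There are at most $\sum_an_a=Q|J|$ of them. By Lemma 9, each satisfies $y_a\ge(1-i^{-2})\min(x_a,2T)-11s$.
- Those with $n_a=0$. Each satisfies $y_a=x_a$.

Consequently,
$$W_T(\chi',e)\ge(1-i^{-2})\,W_{2T}(\chi,e)-11sQ|J|.$$
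By (1), $11sQ|J|\le11sm/\sqrt T\le m/i^2$. This proves (2).

Now choose $n>i_0$ with $2^n\ge m$, and start with a constant coloring. Every edge of size at least $m$ has $W_{T_n}\ge m$. Apply the claim for $i=n-1,n-2,\dots,i_0$. In the final coloring, every such edge satisfies
$$W_{T_{i_0}}\ge m-2m\sum_{i\ge i_0}i^{-2}\ge m/2.$$
Each color contributes at most $T_{i_0}=R/2$, so the edge receives at least $m/R$ colors. ∎

## 4. From many colors to almost all colors

**Proposition 11.** *There is an absolute positive integer $C_2$ such that the following holds. Suppose that $H$ is $h$-splittable and satisfies $(*)$ for an integer $R\ge2^h$. Then for every integer $k\ge1$ and every $0<\varepsilon\le1$, there is a $k$-coloring in which every edge of size at least $R^{C_2}k\varepsilon^{-b}$ misses fewer than $\varepsilon k$ colors.*

We use the following theorem of Marcus, Spielman and Srivastava [11, Theorem 1.2]. For every even $N\ge2$ and every $D\ge3$, there is a loopless $D$-regular multigraph on $N$ nodes whose adjacency matrix has second largest eigenvalue at most $2\sqrt{D-1}$. We call the edges of such a multigraph *links*.

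A color is *heavy* for an edge $e$ if it appears at least $h$ times on $e$, and *light* otherwise.

**Lemma 12.** *Let $N\ge2$ be even, let $d\ge2$ be an integer, and put $\gamma=h/d+\sqrt{2/d}$. Every $dN$-coloring of $V$ can be transformed into an $N$-coloring with the following property. For every edge, the fractions $\alpha$ and $\beta$ of heavy colors in the old and the new coloring satisfy*
$$\alpha\le\beta^2+\gamma(1-\beta).\tag{3}$$

*Proof.* Take a $2d$-regular multigraph as above on $N$ nodes. Identify its $dN$ links with the old color classes, and its nodes with the new colors. Split each old class $X$ by $\sigma_X$, and give the two parts the colors of the two ends of its link.

Fix an edge $e$. Let $L$ be its set of light new colors, and put $\ell=|L|/N=1-\beta$. If $G$ is the adjacency matrix, decomposing $\mathbf 1_L$ into a constant vector and its orthogonal complement gives
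$$\mathbf 1_L^{\mathsf T}G\,\mathbf 1_L\le2d\ell^2N+2\sqrt{2d}\,\ell N.$$
The number of links with at least one end in $L$ is therefore
$$2d|L|-\tfrac12\mathbf 1_L^{\mathsf T}G\,\mathbf 1_L\ge dN\bigl(2\ell-\ell^2-\sqrt{2/d}\,\ell\bigr).$$

Every heavy old class sends a vertex of $e$ to each end of its link. The old classes are disjoint, so each node of $L$ lies on fewer than $h$ heavy links. Thus all but at most $h\ell N$ of the links meeting $L$ are light. Hence
$$1-\alpha\ge\ell(2-\gamma-\ell),\tag{4}$$
which is equivalent to (3). ∎

*Proof of Proposition 11.* Define
$$t=\lceil\log\log(2R)\rceil+4,\qquad r=\lceil2\log(1/\varepsilon)\rceil,$$
$$a_j=0.81\,(2R)^{-2^{-j}},\qquad d_j=\lceil100h/a_j^2\rceil,$$
$$K=2k\,(16h)^r\prod_{j=0}^{t-1}d_j,\qquad m=2hRK.$$
We construct the coloring in three stages. Throughout, $e$ is any edge of size at least $m$. The construction does not depend on $e$.

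*Stage 1.* Take the $m$-coloring from $(*)$, and merge its colors into $K$ groups of size $2hR$. Before merging, $e$ has at least $2hK$ colors. At most $hK$ of them lie in light groups. So at least $K/(2R)$ groups are heavy, and the fraction of heavy colors is at least $a_0$.

*Stage 2.* Apply Lemma 12 with $d=d_0,\dots,d_{t-1}$ in turn. Here and in Stage 3, the choice of $K$ ensures that every new number of colors is an even integer.

At step $j$ we have $\gamma\le a_j^2/100+a_j/10\le0.11a_j$. If $\alpha\ge a_j$, then (3) gives $\beta^2\ge0.89a_j$, and so
$$\beta\ge0.9\sqrt{a_j}=a_{j+1}.$$
At the end of this stage, the fraction of heavy colors is at least $a_t\ge0.81\cdot2^{-1/16}>3/4$.

*Stage 3.* Apply Lemma 12 another $r$ times with $d=16h$. Now $\gamma\le5/16$. Suppose the fraction of light colors is $x\le1/4$ before a step, and $\ell$ after it. By (4),
$$x\ge\ell\,(27/16-\ell).$$
The right side is concave in $\ell$, and exceeds $1/4$ at both $\ell=1/4$ and $\ell=1$. Hence $\ell<1/4$, and then $x\ge23\ell/16\ge\sqrt2\,\ell$.

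After these $r$ steps there are $2k$ colors, and the fraction of light colors is at most $2^{-r/2}/4\le\varepsilon/4$. Merge the colors in pairs. In the resulting $k$-coloring, $e$ misses at most $\varepsilon k/2<\varepsilon k$ colors.

It remains to bound $m$. We have
$$(16h)^r\le16h\,\varepsilon^{-2\log(16h)}=16h\,\varepsilon^{-b}.$$
Also $d_j\le200h\,(2R)^{2^{1-j}}$, so
$$\prod_{j=0}^{t-1}d_j\le(200h)^t(2R)^4.$$
Since $2\le h\le\log R$ and $t=O(\log\log R)$, we have $(200h)^t\le2^{O((\log\log R)^2)}\le R^{O(1)}$. Thus $m\le R^{C_2}k\varepsilon^{-b}$ for an absolute constant $C_2$. ∎

## 5. Proof of Theorem 1

Let $A$ be the **least** admissible integer for $H$, and let $R$ be given by Proposition 8.

Every trace of $H$ is $h$-splittable and has $A$ as an admissible integer. So Propositions 8 and 11 apply to every trace, with the same $R$. Taking $\varepsilon=1/k$ in Proposition 11 shows that $R^{C_2}$ is admissible for $H$. By the minimality of $A$,
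$$A\le R^{C_2}\le h^{C_1C_2h}(\log A)^{4C_2}.$$

There is an absolute constant $C_3$ such that $(\log x)^{4C_2}\le C_3\sqrt x$ for all $x\ge2$. Hence
$$A\le R^{C_2}\le C_3\,h^{C_1C_2h}\sqrt A.$$
This gives $\sqrt A\le C_3h^{C_1C_2h}$, and therefore
$$R^{C_2}\le C_3^2\,h^{2C_1C_2h}\le h^{Ch}$$
for an absolute constant $C$. Theorem 1 now follows from Proposition 11. ∎

## 6. Consequences

The first consequence is the geometric statement behind the conjecture. It needs no assumption on the shapes or on the ambient space.

**Corollary 13.** *Let $\mathcal C$ be any collection of subsets of a set $U$. Suppose that for every $P\subseteq U$, every finite subfamily of $\mathcal C$ covering each point of $P$ at least $h$ times splits into two coverings of $P$. Then for every $P\subseteq U$ and every $k$, every finite subfamily covering each point of $P$ at least $h^{Ch}k^{9+2\log h}$ times splits into $k$ coverings of $P$.*

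*Proof.* Take the members of the subfamily as vertices. For each $p\in P$, let the members containing $p$ form an edge. Given a set $X$ of vertices, apply the hypothesis to the points covered at least $h$ times by $X$. This shows that the hypergraph is $h$-splittable. Now apply Theorem 1 with $\varepsilon=1/k$. ∎

Next, a hereditary guarantee of one vertex of each color implies a guarantee of linearly many.

**Corollary 14.** *If $H$ is $h$-splittable, then for every integer $t\ge1$ there is a 2-coloring in which every edge of size at least $h^{O(h)}t$ has more than $t$ vertices of each color.*

*Proof.* Apply Theorem 1 with $k=4t$ and $\varepsilon=1/4$. Merge the colors into two groups of size $2t$. ∎

Finally, the large edges of a union of $r$ splittable hypergraphs can be properly colored with $r+1$ colors, whereas the product coloring uses $2^r$.

**Corollary 15.** *Let $H_1,\dots,H_r$ be $h$-splittable hypergraphs on the same vertex set. There is an $(r+1)$-coloring in which no edge of any $H_i$ of size at least $h^{Ch}(r+1)^{9+2\log h}$ is monochromatic.*

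*Proof.* We use an argument of Damásdi and Pálvölgyi [4]. By Theorem 1, each $H_i$ has an $(r+1)$-coloring $c_i$ in which every such edge receives all colors. Give each vertex $v$ a color different from $c_1(v),\dots,c_r(v)$. For any color $j$, each large edge of $H_i$ contains a vertex $v$ with $c_i(v)=j$, and this vertex does not receive color $j$. ∎
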